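# Optimal Private Release of Linear Queries in Every Norm Using Variance Component Scores

Claude

*Autonomous unpublished manuscript*

**Abstract.** Statistical agencies publish many counts computed from the same confidential records, and differential privacy requires these counts to be perturbed. How much error is unavoidable for a given collection of linear queries is a long-standing question. Existing general answers concern particular norms. Apart from Euclidean error with fixed privacy parameters, they are loose by factors that grow with the number of queries. We remove these factors by giving each type of record its own variance component and judging a noise distribution by the resulting score statistics. This determines the optimal error up to universal constants for every query matrix, every norm, and all $0<\varepsilon\le1$ and $0\le\delta\le\varepsilon/8$, including pure privacy. When $\delta/\varepsilon>0$ is fixed, the answer has a closed form in terms of the largest small-ball constant of an additive Gaussian process. As an application, we show that in this regime orthogonal range counting on a $d$-dimensional grid of side $n$ has optimal maximum error of order $\varepsilon^{-1}(\log n)^{d+1/2}$.

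**Keywords:** Differential privacy, linear queries, additive Gaussian process, variance component, score statistic, small-ball probability.

## 1 Introduction

Tables of counts are a basic product of official statistics. A health department, for example, may report case counts by census tract, age range and income range. These counts overlap, so one person affects many of them, and exact publication can reveal who is in the data. Differential privacy prevents this by requiring the distribution of the release to be insensitive to any one record (Dwork et al., 2006). The price is error, and an agency needs to know how much of it is necessary.

Suppose there are $N$ types of record, and let $x\in\mathbb Z_+^N$ count the records of each type. A collection of $m$ linear queries has answers

$$Ax=\sum_{j=1}^N x_ja_j,\qquad a_j\in\mathbb R^m. \tag{1}$$

The problem of finding the least private error for a given $A$ goes back to Hardt and Talwar (2010). For pure privacy and Euclidean error, their work and that of Bhaskara et al. (2012) determine it up to powers of $\log m$. Nikolov et al. (2013) obtained polylogarithmic approximations for approximate privacy, using hereditary discrepancy. For fixed privacy parameters, Edmonds et al. (2020) determined the Euclidean error up to a constant. They also placed the maximum error between constant multiples of $\gamma_2(A)$ and $\gamma_2(A)\sqrt{\log m}$, where $\gamma_2$ is the factorization norm. Nikolov and Tang (2024) extended the factorization approach to $\ell_p$ errors with $p\ge2$.

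The remaining gaps cannot be closed by a better analysis of $\gamma_2$. For arbitrary counting queries, non-Gaussian noise removes the factor $\sqrt{\log m}$ (Ghazi et al., 2021; Dagan and Kur, 2022). For running totals the factor is necessary (Bairaktari and Larsen, 2026). To our knowledge, no earlier result determines the error up to constants for all matrices in the maximum norm, for general norms, or under pure privacy.

The difficulty is that factorization norms record only the covariance of the noise, whereas the error also depends on its shape. We therefore work with scores, from a viewpoint resembling that of Wiecha et al. (2026). They model a regression function as a sum of Gaussian processes (GPs), attach a variance component to the terms under test, and detect those terms with a quadratic form in the score. They analyze the sum through small-ball probabilities. We attach a variance component to each term of (1) and apply the same quadratic form to an arbitrary noise distribution. It turns out that these scores account for the whole cost of privacy.

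We prove three results. First, a quantity that we call the score radius determines the optimal error up to universal constants, with the correct dependence on both privacy parameters. Second, the score radius has a dual formula over the variance components. For second moments, this formula reduces to the small-ball constant of an additive GP. Third, we obtain the sharp dependence on the grid size for private range counting in every dimension.

## 2 Background: Differential Privacy (DP)

A mechanism assigns a random vector $M(x)\in\mathbb R^m$ to each $x\in\mathbb Z_+^N$.

**Definition 1.** The mechanism $M$ is $(\varepsilon,\delta)$-DP if
$$P\{M(x)\in S\}\le e^\varepsilon P\{M(x')\in S\}+\delta$$
for every Borel set $S$ and all $x,x'$ with $\|x-x'\|_1=1$. The case $\delta=0$ is called pure privacy.

Fix any norm $\|\cdot\|$ on $\mathbb R^m$, with closed unit ball $K$. The optimal error is

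$$\operatorname{err}_{\varepsilon,\delta}(A)=\inf_{M}\ \sup_{x\in\mathbb Z_+^N}E\|M(x)-Ax\|,$$

where the infimum is over all $(\varepsilon,\delta)$-DP mechanisms. Mechanisms may be biased and may depend on the data in any way. The number of records is not bounded in advance.

We assume that the columns $a_j$ span $\mathbb R^m$. Otherwise we work in their span, since moving an output to a nearest point of the span at most doubles its error. The symbols $\lesssim$ and $\asymp$ hide universal constants. In particular, these constants do not depend on $m$, $N$, $A$ or the norm.

## 3 Variance Component Scores for Private Release

### 3.1 Additive GPs for a query matrix

Let $w_1,\dots,w_N\ge0$ be variance components with sum one, and let $B_1,\dots,B_N$ be independent Brownian motions. Define the additive GP

$$W_w(t)=\sum_{j=1}^N\sqrt{w_j}\,a_jB_j(t),\qquad \Sigma_w=\sum_{j=1}^Nw_ja_ja_j^T.$$

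Its covariance is $\min(t,t')\Sigma_w$, a sum with one rank-one kernel for each type of record.

### 3.2 The score radius

Consider releasing $Ax+Z$, where $Z$ has a smooth positive density $p$. The score for type $j$ is $s_j=\partial_{a_j}\log p$, where $\partial_a=a^T\nabla$. The variance component score statistic is

$$T_w=(\nabla\log p)^T\Sigma_w(\nabla\log p)=\sum_jw_js_j^2 .$$

For $Z\sim N(0,V)$ this equals $Z^TV^{-1}\Sigma_wV^{-1}Z$, the statistic that Wiecha et al. (2026) use, following Zhang and Lin (2003). To treat small $\delta$ we also need higher moments. Write $\|s_j\|_q$ for the $L^q$ norm of $s_j(Z)$.

**Definition 2.** For $2\le q\le\infty$, let $\mathcal P_q$ be the smooth positive densities for which $E\|Z\|$ and all $\|s_j\|_q$ are finite. The score radius is

$$\Lambda_q(A)=\inf_{p\in\mathcal P_q}\ E\|Z\|\cdot\max_j\|s_j\|_q .$$

### 3.3 Interpreting the score radius

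The product in Definition 2 does not change when $Z$ is rescaled. Thus $\Lambda_q$ is the least expected error of a noise distribution whose scores all have size at most one.

Scores have been used in privacy before. Farokhi and Sandberg (2019) minimize Fisher information as a privacy criterion in its own right. Alghamdi et al. (2023) obtain scalar mechanisms from Schrödinger ground states in a small-sensitivity limit. Cai et al. (2023) prove lower bounds by correlating an estimator with the score of the data. Densities with small directional variation also appear in recent work on vector balancing (Guo et al., 2026).

It is not hard to show that small scores imply privacy. Our main step is the converse. DP constrains only whole-record changes, so a private mechanism may be supported on a lattice and have no scores at all. Smoothing it separately in each direction $a_j$ can increase the error by a factor that grows with $N$. We smooth it in all directions at once, at constant cost, by adding rescaled independent copies of its own noise.

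### 3.4 Theoretical results

#### 3.4.1 The optimal error

**Theorem 1.** *Let $0<\varepsilon\le1$ and $0\le\delta\le\varepsilon/8$, and put $q=\log(\varepsilon/\delta)\in(2,\infty]$. For every matrix $A$ and every norm,*

$$\frac{\Lambda_q(A)}{\varepsilon}\ \lesssim\ \operatorname{err}_{\varepsilon,\delta}(A)\ \le\ 2e\,\frac{\Lambda_q(A)}{\varepsilon}.$$

Supplemental Sections S1.2 and S1.3 contain the proof. Theorem 1 shows that smooth additive noise is always optimal up to a constant, and that the error is proportional to $1/\varepsilon$ when $\delta/\varepsilon$ is held fixed. Scores are linear in the direction. Hence, up to a constant, the error depends on $A$ only through the convex hull of $\pm a_1,\dots,\pm a_N$.

#### 3.4.2 Variance components and small-ball constants

We next give a form of $\Lambda_q$ in which one choice of variance components certifies a lower bound. Define

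$$\lambda(w)=\inf\Big\{\sum_jw_j\int(\partial_{a_j}\psi)^2:\ \psi\in C_c^\infty(\operatorname{int}K),\ \int\psi^2=1\Big\},\qquad \Gamma(A)=\sup_w\sqrt{\lambda(w)}.$$

When all $w_j>0$, $\lambda(w)$ is the first Dirichlet eigenvalue of $-\sum_jw_j\partial_{a_j}^2$ on $K$. Because $\lambda$ is concave and nonnegative, the supremum may be restricted to such $w$.

**Theorem 2.** *Let $2\le q<\infty$.*

*(a) $\displaystyle \Lambda_q=\sup_w\inf_{p\in\mathcal P_q}E\|Z\|\Big(\sum_jw_jE|s_j|^q\Big)^{1/q}$.*

*(b) $\Gamma/45\le\Lambda_2\le2\Gamma$ and $\Lambda_2\le\Lambda_q\lesssim q\Lambda_2$.*

*(c) If all $w_j>0$, then for every $r>0$,*
$$-2r^2\log P\Big\{\sup_{t\le1}\|W_w(t)\|\le r\Big\}\le\lambda(w),$$
*and the left side converges to $\lambda(w)$ as $r\to0$.*

The proof is in Supplemental Section S1.4. Part (c) is classical and is included because it identifies $\Gamma$. Together, the two theorems give

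$$\frac{\Gamma(A)}{\varepsilon}\ \lesssim\ \operatorname{err}_{\varepsilon,\delta}(A)\ \lesssim\ \frac{\Gamma(A)}{\varepsilon}\log\frac{\varepsilon}{\delta}\qquad(0<\delta\le\varepsilon/8). \tag{2}$$

For fixed $\delta/\varepsilon$, the squared optimal error is therefore of the order of $\varepsilon^{-2}$ times the largest small-ball constant of $W_w$.

## 4 Applications

Both applications use the maximum norm. Their proofs are in Supplemental Section S2.

### 4.1 Histograms

Let $A$ be the $N\times N$ identity. Then $\lambda(w)=\pi^2/4$ for every $w$, so $\Gamma=\pi/2$. For $N=1$, Laplace noise gives error $1/\varepsilon$ for every $\delta$. For $N\ge\varepsilon/\delta$, a standard packing argument gives error at least $(q-3)/(4\varepsilon)$. Both sides of (2) are thus attained, and the dependence on $q$ in Theorem 1 cannot be replaced by a factor common to all matrices.

### 4.2 Orthogonal range counts

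Suppose each record has $d$ ordered attributes with $n$ levels each. Let $A_{n,d}$ return the counts $\sum_{v\le u}x_v$ for all $u\in\{1,\dots,n\}^d$. The count in any box is a signed sum of at most $2^d$ of these.

For fixed privacy parameters, the known upper bound is $(\log n)^{d+1/2}$; see Nikolov (2017, Section 2.3). Since $\gamma_2(A_{n,d})$ has order $(\log n)^d$ (Matoušek et al., 2020), the result of Edmonds et al. (2020) gives a lower bound of that order. Bairaktari and Larsen (2026) closed the gap for $d=1$. Discrepancy lower bounds cannot close it for $d\ge2$, because the worst-case discrepancy of boxes has order $(\log n)^{d-1/2}$ (Nikolov, 2017; Wei, 2026; Wengiel, 2026).

**Corollary 1.** *For each $d\ge1$ there are $c_d,C_d>0$ such that, for $n\ge2$, $0<\varepsilon\le1$ and $0<\delta\le\varepsilon/8$,*

$$c_d\,\frac{(\log n)^{d+1/2}}{\varepsilon}\le\operatorname{err}_{\varepsilon,\delta}(A_{n,d})\le C_d\,\frac{(\log n)^{d+1/2}}{\varepsilon}\sqrt{\log(\varepsilon/\delta)} .$$

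With equal variance components, $W_w$ is a Brownian sheet with $d+1$ parameters observed on a spatial grid. The lower bound then follows from (2) and the small-ball theorem of Bilyk et al. (2026).

## 5 Discussion

We determined the optimal private error for linear queries up to universal constants, in every norm, for both pure and approximate privacy. Giving each type of record a variance component turns the problem into one about scores. For fixed $\delta/\varepsilon$ it becomes a small-ball problem for an additive GP.

The results have limits. We do not give an efficient algorithm for computing $\Lambda_q$ or sampling the optimal noise, and the lower-bound constant from our proof is very small. The theorems allow databases of any size, and smaller errors may be possible when the number of records is known to be small. The small-ball formula describes only $\Lambda_2$. In particular, Corollary 1 is sharp in $n$ and $\varepsilon$ for fixed $\delta/\varepsilon$, but we have not evaluated $\Lambda_q(A_{n,d})$ for growing $q$.

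## References

The two entries marked † are recent preprints cited from memory. No proof depends on them.

- Alghamdi, W., Asoodeh, S., Calmon, F. P., Gomez, J. F., Kosut, O. and Sankar, L. (2023). Schrödinger mechanisms: optimal differential privacy mechanisms for small sensitivity. *ISIT*.
- Anderson, T. W. (1955). The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. *Proc. Amer. Math. Soc.* 6.
- † Bairaktari, K. and Larsen, K. G. (2026). The binary tree mechanism is optimal for approximate differentially private continual counting.
- Bhaskara, A., Dadush, D., Krishnaswamy, R. and Talwar, K. (2012). Unconditional differentially private mechanisms for linear queries. *STOC*.
- Bilyk, D., Neumayer, S. and Ullrich, T. (2026). The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$. arXiv:2611.09495.
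- Cai, T. T., Wang, Y. and Zhang, L. (2023). Score attack: a lower bound technique for optimal differentially private learning. Preprint.
- Dagan, Y. and Kur, G. (2022). A bounded-noise mechanism for differential privacy. *COLT*.
- Dwork, C., McSherry, F., Nissim, K. and Smith, A. (2006). Calibrating noise to sensitivity in private data analysis. *TCC*.
- Edmonds, A., Nikolov, A. and Ullman, J. (2020). The power of factorization mechanisms in local and central differential privacy. *STOC*.
- Farokhi, F. and Sandberg, H. (2019). Ensuring privacy with constrained additive noise by minimizing Fisher information. *Automatica* 99.
- Ghazi, B., Kumar, R. and Manurangsi, P. (2021). On avoiding the union bound when answering multiple differentially private queries. *COLT*.
- † Guo, Fang and Lu (2026). Vector balancing and directional total variation.
- Hardt, M. and Talwar, K. (2010). On the geometry of differential privacy. *STOC*.
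- Matoušek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.*
- Nikolov, A. (2017). Tighter bounds for the discrepancy of boxes and polytopes. arXiv:1701.05532.
- Nikolov, A., Talwar, K. and Zhang, L. (2013). The geometry of differential privacy: the sparse and approximate cases. *STOC*.
- Nikolov, A. and Tang, H. (2024). General Gaussian noise mechanisms and their optimality for unbiased mean estimation. *ITCS*.
- Ransford, T. (1995). *Potential Theory in the Complex Plane*. Cambridge University Press.
- Sznitman, A.-S. (1998). *Brownian Motion, Obstacles and Random Media*. Springer.
- Talagrand, M. (1994). The small ball problem for the Brownian sheet. *Ann. Probab.* 22.
- Wei, Z. (2026). Tight bounds for Tusnády's problem in the plane. arXiv:2610.08130.
- Wengiel, N. (2026). Resolving Tusnády's problem. arXiv:2611.06998.
- Wiecha, N., Harrington, C. E., Qaqish, A., Zhou, H., Serre, M., Eaves, L. A., Fry, R. and Li, D. (2026). Hypothesis testing for nonlinear and interactive effects using additive Gaussian processes. Preprint.
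- Zhang, D. and Lin, X. (2003). Hypothesis testing in semiparametric additive mixed models. *Biostatistics* 4.

# Supplemental Materials

## S1 Proofs

### S1.1 Notation and definitions

Inequalities between measures hold on every Borel set. We write $\tau_b$ for translation by $b$, $*$ for convolution, and $|\sigma|$ for the variation measure of a signed measure $\sigma$. The vector $G$ is standard Gaussian in $\mathbb R^m$, and $\varphi_t$ is the density of $tG$.

A probability measure $\nu$ is **$(\varepsilon,\delta)$-stable for $b$** if $\nu(S\pm b)\le e^\varepsilon\nu(S)+\delta$ for all Borel $S$ and both signs. Equivalently, the positive part of $\tau_{\pm b}\nu-e^\varepsilon\nu$ has mass at most $\delta$. If the law of $Z$ is stable for every $a_j$, then $Ax+Z$ is $(\varepsilon,\delta)$-DP. Iterating the definition gives, for integers $L\ge1$,

$$\nu(S\pm Lb)\le e^{L\varepsilon}\nu(S)+\frac{\delta}{\varepsilon}\,(e^{L\varepsilon}-1). \tag{S1}$$

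### S1.2 From scores to privacy

**Lemma 1.** *Let $2\le q\le\infty$ and $0<\varepsilon\le1$. If a smooth positive density $p$ satisfies $\|\partial_b\log p\|_q\le\varepsilon/(2e)$, then its law $\nu$ is $(\varepsilon,\varepsilon e^{-q})$-stable for $b$.*

*Proof.* For $q=\infty$, integrate the bound on $\partial_b\log p$ along a segment.

For finite $q$, put $\psi=p^{1/q}$ and $y=\varepsilon/(2eq)$. The Lebesgue $L^q$ norm of $\partial_b\psi$ is at most $y$. By Minkowski's inequality, so is the norm of $\psi(\cdot\pm b)-\psi$. Hence
$$\nu(S\pm b)^{1/q}\le\nu(S)^{1/q}+y.$$
Convexity gives $(v+y)^q\le u^{1-q}v^q+(1-u)^{1-q}y^q$ for $0<u<1$. Take $u=e^{-\varepsilon/q}$. Then $u^{1-q}\le e^\varepsilon$ and $1-u\ge\varepsilon/(2q)$, so the last term is at most $\varepsilon e^{-q}/(2q)$. ∎

### S1.3 From privacy to scores

We first replace the mechanism by additive noise. Reductions of this kind appear in Bhaskara et al. (2012).

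**Lemma 2.** *If an $(\varepsilon,\delta)$-DP mechanism has error at most $r$, there is a random vector $Z$ with $E\|Z\|\le r$ whose law is $(\varepsilon,\delta)$-stable for every $a_j$.*

*Proof.* Let $X$ be uniform on $\{1,\dots,n\}^N$ and put $Z_n=M(X)-AX$. Let $X'$ be obtained by changing the $j$th coordinate of $X$ by $\pm1$. The laws of $X$ and $X'$ are at total variation distance $1/n$. For continuous $f:\mathbb R^m\to[0,1]$, applying DP conditionally on $X$ gives

$$Ef(Z_n\mp a_j)=Ef\{M(X)-AX'\}\le e^\varepsilon Ef\{M(X')-AX'\}+\delta\le e^\varepsilon\{Ef(Z_n)+1/n\}+\delta .$$

Since $E\|Z_n\|\le r$, a subsequence converges in law to some $Z$ with $E\|Z\|\le r$. The inequality passes to the limit and extends to Borel sets by regularity. ∎

The next lemma shows that summing independent copies makes the additive term in the stability inequality exponentially small, while the multiplicative term stays bounded.

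**Lemma 3.** *If $\nu$ is $(1,\beta)$-stable for $b$ with $\beta\le1/2$, then $\nu^{*k}$ is $(\log28,\beta^{2k/5})$-stable for $b$, for every $k\ge1$.*

*Proof.* Let $\tau$ be $\tau_b$ or $\tau_{-b}$. Put $\nu_1=\tau^{-1}(\tau\nu-e\nu)_+$ and $\nu_0=\nu-\nu_1$. These measures are nonnegative, $\nu_1$ has mass at most $\beta$, and $\tau\nu_0\le e\nu$. Expand

$$\tau\nu^{*k}=\sum_{i=0}^k\binom ki\,\tau\big(\nu_0^{*i}*\nu_1^{*(k-i)}\big).$$

For $i\ge k/10$, apply $\tau$ to one factor $\nu_0$ and use $\binom ki\le10\binom{k-1}{i-1}$. These terms sum to at most
$$10e\,\nu*(\nu_0+\nu_1)^{*(k-1)}\le28\,\nu^{*k}.$$
The entropy bound gives $\sum_{i<k/10}\binom ki\le2^{k/2}$. The other terms therefore have total mass at most $2^{k/2}\beta^{9k/10}\le\beta^{2k/5}$. ∎

We now come to the main step. It uses the Bernstein–Walsh theorem (Ransford, 1995, Section 6.3): if $f$ is holomorphic near a closed Jordan region, there are $C<\infty$ and $\rho<1$ such that, for every $n$, some polynomial of degree at most $n$ approximates $f$ on that region within $C\rho^n$. The telescoping over dyadic steps is in the spirit of Marchaud's inequality.

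**Lemma 4.** *Suppose the law $\nu$ of $Z$ is $(1,\beta)$-stable for every column of $A$, where $0\le\beta\le1/2$. If $\beta>0$ and $2\le q<\infty$, then*
$$\Lambda_q(A)\lesssim\Big(1+\frac{q}{\log(1/\beta)}\Big)E\|Z\|.$$
*If $\beta=0$, then $\Lambda_\infty(A)\lesssim E\|Z\|$.*

*Proof.* **Step 1: polynomial approximations to the logarithm.** Put
$$\theta=28-\tfrac1{28},\qquad R=28-\tfrac1{56},\qquad \Omega=\{\zeta\in\mathbb C:|\zeta-28|\le R\}.$$
The disc $\Omega$ lies in the open right half-plane and contains the disc $|\zeta-1|\le1/2$. Both $\Omega$ and $\{\zeta^2:\zeta\in\Omega\}$ lie in a closed annular sector contained in $\mathbb C\setminus(-\infty,0]$.

By the Bernstein–Walsh theorem, there are a universal integer $d_0$ and polynomials $P_i$, $i\ge0$, of degree at most $d_0(i+1)$, with $|P_i-\log|\le4^{-i}$ on this sector. For $i\ge1$ put
$$Q_i(\zeta)=P_i(\zeta)-\tfrac12P_{i-1}(\zeta^2).$$
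Both $P_i$ and $Q_i$ have degree at most $n_i=2d_0(i+1)$. Since $\log\zeta^2=2\log\zeta$ on $\Omega$,

$$\sup_\Omega|P_i|\lesssim1,\qquad \sup_\Omega|Q_i|\le3\cdot4^{-i}. \tag{S2}$$

**Step 2: the new noise.** If $\beta>0$, let $\kappa=2^{-q-8}$, and let $k$ be the least positive integer with $\beta^{2k/5}\le\kappa$. Then $k\le1+9q/\log(1/\beta)$. If $\beta=0$, let $\kappa=0$ and $k=1$.

Take independent vectors $U_{il}\sim\nu^{*k(i+1)}$, also independent of $G$. For $t>0$ define

$$Y=tG+\sum_{i\ge0}2^{-i}\sum_{l=1}^{n_i}U_{il}.$$

The series converges absolutely almost surely, and $\sum_i(i+1)^22^{-i}=12$ gives

$$E\|Y\|\le tE\|G\|+24d_0k\,E\|Z\|. \tag{S3}$$

The density $p$ of $Y$ is smooth and positive, and it does not depend on a choice of column. Fix a column $b$. It remains to bound the score $s=\partial_b\log p$.

**Step 3: one scale.** Define $(S_if)(z)=f(z+2^{-i}b)$, and let $\mu_i$ be the law of $2^{-i}U_{i1}$. By Lemma 3, $\mu_i$ is $(\log28,\kappa^{i+1})$-stable for $2^{-i}b$.

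Write $\tau=\tau_{-2^{-i}b}$. The two stability inequalities give
$$\tau\mu_i\le28\mu_i+\xi',\qquad \tau\mu_i\ge(\mu_i-\xi'')/28,$$
for nonnegative measures $\xi',\xi''$ of mass at most $\kappa^{i+1}$. Hence $\sigma=\tau\mu_i-28\mu_i$ satisfies $|\sigma|\le\theta\mu_i+\xi$, where $\xi\ge0$ has mass at most $2\kappa^{i+1}\le1/112$.

For $0\le\ell\le n_i$, write $p=\mu_i^{*\ell}*p_\ell$, where $p_\ell$ is the density of the remaining terms of $Y$. Apply each factor $S_i-28$ to a different copy of $\mu_i$. This gives

$$|(S_i-28)^\ell p|=|\sigma^{*\ell}*p_\ell|\le(\theta\mu_i+\xi)^{*\ell}*p_\ell=\theta^\ell p+g_{i\ell},$$

where $g_{i\ell}\ge0$ and $\int g_{i\ell}\le2\kappa^{i+1}\ell\,(\theta+1/112)^{\ell-1}$.

Let $P$ have degree at most $n_i$. By Cauchy's estimate, its $\ell$th Taylor coefficient at $28$ is at most $R^{-\ell}\sup_\Omega|P|$ in modulus. Since $\theta+1/112<R$, we can sum over $\ell$. We obtain a universal $C_1$ and a function $g_i\ge0$ with

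$$|P(S_i)p|\le C_1\sup_\Omega|P|\,(p+g_i),\qquad\int g_i\le\kappa^{i+1}. \tag{S4}$$

**Step 4: recovering the derivative.** Put $D_i=2^iP_i(S_i)$. We claim that $D_ip\to\partial_bp$ pointwise.

Write $P_i(\zeta)=\sum_\ell\alpha_{i\ell}(\zeta-1)^\ell$. Cauchy's estimate for $P_i-\log$ on $|\zeta-1|\le1/2$ gives
$$|\alpha_{i0}|\le4^{-i},\qquad|\alpha_{i1}-1|\le2\cdot4^{-i},\qquad|\alpha_{i\ell}|\le2^{\ell+1}.$$
The terms with $\ell\le1$ in $D_ip$ therefore converge to $\partial_bp$.

Fourier inversion for $\varphi_t$ gives $\sup|\partial_b^\ell p|\le C_0(C_0\sqrt\ell)^\ell$ for $\ell\ge1$, with $C_0=C_0(t,b,m)$. Also $\sup|(S_i-1)^\ell p|\le2^{-i\ell}\sup|\partial_b^\ell p|$. The remaining terms are thus bounded by

$$2^{i+1}C_0\sum_{\ell=2}^{n_i}\big(2^{1-i}C_0\sqrt{n_i}\big)^\ell=O(n_i2^{-i}),$$

which tends to zero. This proves the claim. The constant $C_0$ is not used again.

**Step 5: tails of the score.** Since $S_{i-1}=S_i^2$, we have $D_i-D_{i-1}=2^iQ_i(S_i)$. For every $I\ge0$, Step 4 gives

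$$\partial_bp=2^IP_I(S_I)p+\sum_{i>I}2^iQ_i(S_i)p .$$

By (S2) and (S4), there is a universal $C_2$ such that
$$|\partial_bp|\le C_22^I(p+\tilde g_I),\qquad \tilde g_I\ge0,\qquad\int\tilde g_I\le\kappa^{I+1}.$$
Wherever $|s|>2C_22^I$ we must have $p<\tilde g_I$. Consequently,

$$P\{|s(Y)|>2C_22^I\}\le\kappa^{I+1}\qquad(I\ge0).$$

If $\beta=0$, this gives $\|s\|_\infty\le2C_2$. Otherwise,
$$E|s(Y)|^q\le(2C_2)^q\Big\{1+\sum_{I\ge0}(2^q\kappa)^{I+1}\Big\}\le2(2C_2)^q,$$
so $\|s\|_q\le3C_2$. These bounds hold for every column. Combine them with (S3) and let $t\to0$. ∎

*Proof of Theorem 1.* For the upper bound, take any $p\in\mathcal P_q$ and rescale it so that $\max_j\|s_j\|_q=\varepsilon/(2e)$. By Lemma 1, $Ax+Z$ is $(\varepsilon,\delta)$-DP. Taking the infimum over $p$ gives the bound.

For the lower bound, take a mechanism with error $r<\infty$, and let $Z$ be given by Lemma 2. Put $L=\lfloor1/\varepsilon\rfloor\ge1/(2\varepsilon)$. By (S1), the law of $Z$ is $(1,\beta)$-stable for every $La_j$, with $\beta=2\delta/\varepsilon\le1/4$. If $\delta>0$, then $\log(1/\beta)=q-\log2\ge q/2$. If $\delta=0$, then $\beta=0$. In both cases Lemma 4 gives
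$$L\Lambda_q(A)=\Lambda_q(LA)\lesssim r. \qquad∎$$

### S1.4 Proof of Theorem 2

*Part (a).* Denote the right side by $v$. Clearly $v\le\Lambda_q$.

Let $\mathcal P'=\{p\in\mathcal P_q:E\|Z\|\le1\}$ and $J_j(p)=\int|\partial_{a_j}p|^q\,p^{1-q}$. By rescaling,
$$\Lambda_q^q=\inf_{\mathcal P'}\max_jJ_j,\qquad v^q=\sup_w\inf_{\mathcal P'}\sum_jw_jJ_j .$$
Each $J_j$ is convex in $p$, and $\mathcal P'$ is convex. Hence
$$\mathcal C=\{y\in\mathbb R^N:\text{ some }p\in\mathcal P'\text{ has }J_j(p)\le y_j\text{ for all }j\}$$
is convex. Suppose it missed $\{y:\max_jy_j<v^q+\eta\}$ for some $\eta>0$. A separating hyperplane would give weights $w$ with $\sum_jw_jy_j\ge v^q+\eta$ on $\mathcal C$, contradicting the formula for $v^q$. Thus $\Lambda_q\le v$.

*Part (b).* Fix $w$, let $\psi$ be admissible in the definition of $\lambda(w)$, and put $p=\psi^2*\varphi_t$. Then $E\|Z\|\le1+tE\|G\|$. The Cauchy–Schwarz inequality gives
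$$(\partial_{a_j}p)^2\le4p\,\{(\partial_{a_j}\psi)^2*\varphi_t\},$$
so $ET_w\le4\sum_jw_j\int(\partial_{a_j}\psi)^2$. Let $t\to0$ and apply (a) to obtain $\Lambda_2\le2\Gamma$.

Conversely, take $p\in\mathcal P_2$, rescale so that $\max_j\|s_j\|_2=1$, and put $r=E\|Z\|$. Since $\int|p(\cdot+a_j)-p|\le E|s_j|\le1$, the laws of $Z$ and $Z+a_j$ are within total variation distance $1/2$. Two conclusions follow.

First, the law of $Z$ is $(1,1/2)$-stable for every column. Lemma 4 gives $\Lambda_q\lesssim qr$, and hence $\Lambda_q\lesssim q\Lambda_2$. The inequality $\Lambda_2\le\Lambda_q$ is immediate.

Second, $\|a_j\|\le10r$. Otherwise $5rK$ and $5rK+a_j$ would be disjoint. They have probability at least $4/5$ under $Z$ and $Z+a_j$ respectively, which would force a total variation distance of at least $3/5$.

Now put $\chi(z)=\min\{1,(3-\|z\|/r)_+\}$ and $\psi=\chi\sqrt p$. This Lipschitz function vanishes outside $3rK$, so it is an $H^1$ limit of smooth functions compactly supported in the interior of $3rK$. Markov's inequality gives $\int\psi^2\ge1/2$. Since $|\partial_{a_j}\chi|\le10$ almost everywhere, $\int(\partial_{a_j}\psi)^2\le(10+1/2)^2$. Therefore $\lambda(w)/(9r^2)\le2(10.5)^2$ for every $w$, which gives $\Gamma\le45r$. Taking the infimum over $p$ gives $\Gamma\le45\Lambda_2$.

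*Part (c).* Let $F_u(z)$ be the probability that $z+W_w$ stays in $\operatorname{int}K$ up to time $u$. We use two standard facts about Brownian motion killed on leaving a bounded domain (Sznitman, 1998, Chapter 3). The first Dirichlet eigenfunction $\psi>0$ satisfies
$$\int\psi F_u=e^{-\lambda(w)u/2}\int\psi,$$
and $u^{-1}\log F_u(0)\to-\lambda(w)/2$ as $u\to\infty$.

Anderson's (1955) inequality states that translating a symmetric convex set cannot increase its centered Gaussian measure. Hence $F_u(z)\le F_u(0)$, and so $F_u(0)\ge e^{-\lambda(w)u/2}$. Brownian scaling with $u=r^{-2}$ gives the inequality and the limit. For the limit, the closed ball is handled by comparison with slightly larger open balls. ∎

## S2 Proofs for the applications

### S2.1 Histograms

Suppose a mechanism has error $r$, and let $\nu$ be the law from Lemma 2. Then $\nu(2rK)\ge1/2$. For $L=\lfloor4r\rfloor+1$, the $N$ sets $2rK+La_j$ are disjoint, so one of them has mass at most $1/N\le e^{-q}$. By (S1), $1/2\le2e^{L\varepsilon-q}$. Hence $(4r+1)\varepsilon\ge q-\log4$, which gives $r\ge(q-3)/(4\varepsilon)$.

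### S2.2 Proof of Corollary 1

*Lower bound.* Let $\mathbb B$ be the Brownian sheet on $[0,1]^{d+1}$, with covariance $\prod_i\min(y_i,y_i')$. Bilyk et al. (2026), extending the two-parameter theorem of Talagrand (1994), prove that for some $c>0$ depending on $d$ and all small $r$,

$$-\log P\{\sup|\mathbb B|\le r\}\ge c\,r^{-2}\{\log(1/r)\}^{2d+1}. \tag{S5}$$

Take $w_j=n^{-d}$. Comparing covariances shows that $W_w(t)$ has the same law, as a process in $t\in[0,1]$, as the array $\mathbb B(t,u/n)$, $u\in\{1,\dots,n\}^d$.

Let $\mathbb B_n$ be the multilinear interpolation of $\mathbb B$ on this grid in the last $d$ variables. Then $\sup|\mathbb B_n|$ has the law of $\sup_{t\le1}\|W_w(t)\|_\infty$. Each function $y\mapsto\min(y,u_i/n)$ equals its own linear interpolant. Hence $\mathbb B-\mathbb B_n$ is uncorrelated with the grid values, and is therefore independent of $\mathbb B_n$.

Put $r=n^{-1/4}$. The sheet is almost surely Hölder continuous of order $1/3$, so $P\{\sup|\mathbb B-\mathbb B_n|\le r\}\ge1/2$ for large $n$. By independence and Theorem 2(c),

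$$P\{\sup|\mathbb B|\le2r\}\ge\tfrac12P\{\sup|\mathbb B_n|\le r\}\ge\tfrac12e^{-\lambda(w)/(2r^2)} .$$

Comparison with (S5) gives $\lambda(w)\ge c'(\log n)^{2d+1}$ for large $n$. Since $\lambda(w)>0$ for each $n$, decreasing $c'$ covers all $n\ge2$. The lower bound now follows from (2).

*Upper bound.* This is the standard dyadic mechanism. Enlarge $n$ to a power of two, and put $h=(1+\log_2n)^d$. Each grid point lies in $h$ dyadic boxes, and each query is a disjoint union of at most $h$ of them.

Add independent $N(0,\sigma^2)$ noise to every dyadic count, with $\sigma=2e\sqrt{qh}/\varepsilon$. The score for one record is $N(0,h/\sigma^2)$, so its $L^q$ norm is at most $\varepsilon/(2e)$. By Lemma 1 the noisy counts are $(\varepsilon,\delta)$-DP, and so are the answers formed by summing them. Each answer has centered Gaussian error with variance at most $h\sigma^2$. The expected maximum error is therefore at most

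$$\sigma\sqrt{2h\log(2n^d)}\le C_d\,\frac{\sqrt q\,(\log n)^{d+1/2}}{\varepsilon}. \qquad∎$$
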